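\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\D{\mathcal D}
\newcommand\T{\mathcal T}
\newcommand\e{\mathbf e}
\newcommand\eps{\varepsilon}
\newcommand\s{\sigma}
\newcommand\Var{\operatorname{Var}}
\newcommand\err{\mathrm{err}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title[Annihilating random walks with different drifts]{Self-organisation of annihilating random walks with different drifts: Orders of decay and exact asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Annihilating particles, random walks, density decay, white noise}

\begin{document}

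\begin{abstract}
This article studies the reaction $A+B\to\emptyset$ on $\Z^d$ when the two species perform finite-range random walks with different drifts. The initial configuration is i.i.d.\ and contains both species in equal proportions. Kang and Redner predicted in 1985 that the density decays as $t^{-(d+1)/4}$ up to dimension three, and as $t^{-1}$ above. We prove this prediction in every dimension.

We first obtain the order of decay up to dimension three, by comparing the collisions forced by the difference of drifts with the number of available particles.

We then find the exact asymptotics in every dimension except three. In dimensions one and two the amplitude is given by a recursion driven by white noise, which extends the description of ballistic annihilation by the extrema of a Brownian motion. From dimension four on, the amplitude is the Green function at the origin of the relative walk.
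\end{abstract}

\maketitle

\section{Introduction}

A two-type annihilating system consists of particles of types $A$ and $B$ performing independent random walks on $\Z^d$. When two particles of opposite types meet, both are removed. If the two types are equally frequent at the start, they keep a common density $\rho(t)$, and the basic question is how fast it tends to zero.

The rate equation $\rho'=-\gamma\rho^2$ suggests a decay in $1/t$. It was noticed in \cite{OZ,TW} that this fails in low dimension. Collisions conserve the excess of one type over the other, so the system organises itself into growing regions dominated by a single type. When both species perform the same simple random walk, M.~Bramson and J.~Lebowitz proved that $\rho(t)$ has order $t^{-\min(d/4,1)}$ \cite{BL91} and found the amplitude for $d\le3$ \cite{BL01}. Their arguments use the equality of the two motions in an essential way. Lower bounds for different jump rates were obtained in \cite{CRS18,JJLS}.

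The picture changes when the species have different drifts, as opposite charges do in an electric field. The fate of a particle then depends on the initial excess in a tube of length $t$ and width $\sqrt t$, whose volume is $t^{(d+1)/2}$. K.~Kang and S.~Redner \cite{KR} predicted that
\begin{equation}\label{eq:KR}
\rho(t)\asymp\begin{cases}t^{-(d+1)/4}&\text{if }d\le3,\\ t^{-1}&\text{if }d\ge3.\end{cases}
\end{equation}

This has been confirmed in two degenerate situations. The first is deterministic motion on the line, known as ballistic annihilation or as the gliders automaton \cite{EF,BF,HS}. The second is the case where one species does not move. On the line it was studied in \cite{CRS14}. The closest result to ours is due to A.~Bou-Rabee and C.~Panagiotis \cite{BP}, who consider an oriented walk among immobile particles. They prove that the density is equivalent to a constant times $t^{-3/4}$ for $d=2$, and that its sum over times up to $t$ has order $\log t$ for $d\ge3$. Their method is a comparison with an optimal stopping problem, which relies on the immobility of one species. We know of no proof of \eqref{eq:KR} for two randomly moving species.

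\medskip
In the present work we prove \eqref{eq:KR} for arbitrary irreducible finite-range walks with different drifts. Our starting point is the method developed by B.~Hellouin de Menibus and M.~Sablik \cite{HS} for one-dimensional cellular automata. It has two parts:
\begin{itemize}
\item particles with different speeds must \emph{clash}, and since collisions are destructive, their total density is at most the density of particles;
\item for two speeds, the survivors can be read from the extrema of the partial sums of the initial configuration (an idea going back to \cite{BF}), and these sums can be replaced by a Brownian motion.
\end{itemize}
Both parts use the order of the line, whereas our particles can go around each other. The two main sections of the article provide a replacement for each of them.

\medskip
\paragraph{\textbf{Orders of decay}} In Section~\ref{sec:order} we prove that many $A$-particles placed upstream of many $B$-particles produce a proportional number of annihilations. We combine this with a variance bound, which comes from the Efron--Stein inequality and the tracers of \cite{BL91,CRS18}. This gives the upper bound in \eqref{eq:KR} for all $d$ and the lower bound for $d\le3$ (Theorem~\ref{thm:order}).

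\medskip
\paragraph{\textbf{Exact asymptotics}} In Section~\ref{sec:exact} we determine the amplitude. Denote by $w$ the difference of the drifts and by $\s^2$ the variance of the initial charge of a site.
\begin{description}
\item[Sections~\ref{sec:recursion} to~\ref{sec:proof}] for $d\le2$ we show that $\rho(t)\sim\kappa\,\s|w|^{-1/2}t^{-(d+1)/4}$ (Theorem~\ref{thm:low}). We have $\kappa=(2\pi)^{-1/2}$ if $d=1$. If $d=2$, $\kappa$ depends only on the transversal variances of the two walks. This last case is the main difficulty of the article. The limiting dynamics has no diffusion along the drift, and the optimal stopping problem of \cite{BP} becomes a problem of switching between two motions.
\item[Section~\ref{sec:high}] for $d\ge4$ we show that $\rho(t)\sim1/(\gamma t)$ with an explicit $\gamma$ (Theorem~\ref{thm:high}), which completes the proof of \eqref{eq:KR}. The strategy is the one used by J.~van den Berg and H.~Kesten \cite{BK} for coalescing walks.
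\end{description}
In the critical dimension $d=3$ we obtain the order $1/t$ but not the amplitude.

\medskip
Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on the model, but never on the time or on the scale under consideration. We write $\langle f,\mu\rangle$ for the integral of $f$ against $\mu$.

\section{Clashing particles: orders of decay}\label{sec:order}

In this section we estimate the density up to multiplicative constants.

\subsection{Particles}

\subsubsection{Definition of the system}

Let $\omega_A,\omega_B:\Z^d\setminus\{0\}\to[0,\infty)$ be finitely supported functions, each of whose supports generates the group $\Z^d$. An \emph{$A$-walk} $X^A$ jumps by $z$ at rate $\omega_A(z)$, and its drift is $v_A=\sum_z z\,\omega_A(z)$. The same notation is used for $B$. We always assume that
\[w=v_A-v_B\neq0.\]
We put $\e=w/|w|$ and denote by $x^\perp\in\R^{d-1}$ the component of $x$ orthogonal to $\e$.

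\begin{definition}[Annihilating system]
Let $(\eta_0(x))_{x\in\Z^d}$ be i.i.d.\ integers with mean $0$, variance $\s^2>0$ and finite moments of all orders. The site $x$ initially holds $\eta_0(x)^+$ particles of type $A$ and $\eta_0(x)^-$ particles of type $B$. Each particle receives an independent walk of its type, its \emph{putative path}, and an independent uniform \emph{priority}. It follows its path until it is annihilated. A particle that jumps onto a site holding the other type annihilates with the particle of highest priority there.

We denote by $\eta_t^+(x)$ and $\eta_t^-(x)$ the numbers of $A$- and $B$-particles at $x$ at time $t$. We put $\eta_t=\eta_t^+-\eta_t^-$ and $\rho(t)=\E\,\eta_t^+(0)$.
\end{definition}

This is the construction of \cite{CRS18}, with two jump laws instead of one. We check below that it makes sense for infinitely many particles.

\subsubsection{Tracers}

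\begin{lemma}[Tracer]\label{lem:tracer}
Consider a finite system, and the system obtained by deleting one particle starting from $z$. At every time $t$ their sets of living particles differ by exactly one particle, whose position we denote by $Y_t$. The difference of the two signed configurations is $\pm\delta_{Y_t}$, with a constant sign. Furthermore $Y_t=z+tv_B+\tau_tw+M_t$, where $0\le\tau_t\le t$ and, conditionally on $\eta_0$,
\begin{equation}\label{eq:tail}
\mathbb P\Big(\sup_{s\le t}|M_s|\ge u\sqrt t\Big)\le Ce^{-cu}\qquad(t\ge1,\ u\ge0).
\end{equation}
\end{lemma}

\begin{proof}
The two systems undergo the same changes until the extra particle $o$ annihilates with some particle $o'$. In the system that does not contain $o$, there are two possibilities. Either $o'$ survives and becomes the extra particle, or it annihilates with a particle $o''$ of the type of $o$, and then $o''$ becomes the extra particle of the first system. In both cases the new extra particle is at the site where $o$ died, and the sign of the difference is unchanged.

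Thus $Y$ jumps with the rates $\omega_A$ or $\omega_B$ according to the type of the extra particle. Let $\tau_t$ be the time spent with type $A$. Then $M$ is a martingale with bounded jumps occurring at a bounded rate. We get \eqref{eq:tail} from the exponential supermartingale of each coordinate, with parameter $\pm t^{-1/2}$.
\end{proof}

Add the particles site by site. By \eqref{eq:tail}, the probability that the site $z$ changes the evolution in a given bounded space-time window is summable in $z$. Hence the finite systems converge almost surely, and the limit does not depend on the order of the sites. This defines the infinite system and shows that it commutes with translations. Since \eqref{eq:tail} is uniform, Lemma~\ref{lem:tracer} holds for the infinite system too.

By translation invariance (mass transport), $\rho(t)-\rho(t+s)$ is the expected number of annihilations per site during $(t,t+s]$. It is also the expected number of particles of a given type that are alive at a given site at time $t$ and dead at time $t+s$. In particular $\rho$ is nonincreasing and $\E\,\eta_t^-(0)=\rho(t)$.

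\subsubsection{Random walk estimates}

The \emph{relative walk} $Z=X^A-X^B$ has drift $w$. Denote by $\pi^A_t,\pi^B_t,\pi_t$ the laws at time $t$ of $X^A,X^B,Z$ started from $0$. We use three standard facts.
\begin{enumerate}
\item[(W1)] The law at time $t\ge1$ of a finite-range walk whose jumps generate $\Z^d$ and whose drift is $v$ is at most $Ct^{-d/2}(1+|x-tv|/\sqrt t)^{-2}$ at the point $x$.
\item[(W2)] For every $M$ there is $c>0$ such that $\pi_t(x)\ge ct^{-d/2}$ if $t$ is large and $|x-tw|\le M\sqrt t$.
\item[(W3)] Let $\zeta_t$ be one of $Z_t$, $X^A_t-tv_B$ and $X^B_t-tv_A$, with any starting point. For $L\ge1$, the integral $\int_0^\infty(1+|\zeta_t\cdot\e|/L)^{-2}dt$ has mean at most $CL$ and second moment at most $CL^2$.
\end{enumerate}
The local limit theorem gives (W2) and the uniform bound $Ct^{-d/2}$. The decay factor in (W1) follows by cutting the walk at time $t/2$ and using Chebyshev's inequality. In (W3), $\zeta\cdot\e$ has a nonzero drift, so it spends a bounded expected time in each unit interval. This gives the mean, and the Markov property gives the second moment.

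\subsection{Fluctuations of the number of particles}

\begin{definition}[Rescaled system]\label{def:rescale}
For a real $n\ge1$, a site $x$ at time $n^2t$ is given the coordinates
\[q=\frac{(x-n^2t\,v_B)\cdot\e}{|w|n^2},\qquad p=t-q,\qquad y=\frac{(x-n^2t\,v_B)^\perp}{n}.\]
Each particle is given the mass $m_n=(\s^2|w|n^{d+1})^{-1/2}$. We denote by $a_t^n$ and $b_t^n$ the resulting measures of $A$- and $B$-particles at time $n^2t$, and we put
\[\xi^n=a^n_0-b^n_0,\qquad \D_n(t)=\s^{-1}|w|^{1/2}n^{(d+1)/2}\rho(n^2t).\]
\end{definition}

At this scale an $A$-particle has an almost constant $p$ and a $B$-particle has an almost constant $q$. They cross at time $p+q$. At a fixed time we use $(p,y)$ or $(q,y)$ as coordinates, whichever is convenient. The mean density of $a^n_t$ is $\D_n(t)$, and $\xi^n$ converges to a standard white noise by the central limit theorem.

\begin{proposition}[Fluctuations]\label{prop:var}~
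\begin{enumerate}
\item For $f\in\ell^1(\Z^d)$, the variances of $\langle f,\eta_t^+\rangle$, $\langle f,\eta_t^-\rangle$ and $\langle f,\eta_t\rangle$ are at most $\s^2\|f\|_2^2$.
\item Let $t\ge1$ and let $Q$ be a box of length $|w|t$ along $\e$ and of width $\sqrt t$. Then $\|\eta_t^\pm(Q)-\rho(t)|Q|\|_{L^m}\le C_mt^{(d+1)/4}$ for every $m\ge2$.
\item If $F(q,y)$ is Lipschitz with compact support and $n^{-2}\le s\le1$, then
\[\E\,\langle F,a^n_s-b^n_s-\xi^n\rangle^2\le C_F\,s.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Each of these quantities is a function $\Phi$ of independent data attached to the sites. Let $\Phi^z$ be its value when the site $z$ is emptied. The Efron--Stein inequality \cite[Theorem~3.1]{BLM} and its $L^m$ version state that
\[\Var\Phi\le\sum_z\E(\Phi-\Phi^z)^2,\qquad \|\Phi-\E\Phi\|_{L^m}^2\le C_m\sum_z\|\Phi-\Phi^z\|_{L^m}^2.\]
(The second one follows from the inequalities of Burkholder and Minkowski, applied to the martingale that reveals the sites one at a time.) Emptying $z$ one particle at a time produces $|\eta_0(z)|$ tracers $Y^{z,i}$.

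(1) We have $(\Phi-\Phi^z)^2\le|\eta_0(z)|\sum_if(Y_t^{z,i})^2$. The joint law of $\eta_0(z)$ and of the displacements $Y_t^{z,i}-z$ does not depend on $z$. Summing over $z$ gives $\s^2\|f\|_2^2$.

(2) Let $\ell(z)$ be the distance from $z$ to $Q-tv_B-[0,t]w$. The difference $|\Phi-\Phi^z|$ is at most the number of tracers in $Q$ at time $t$. By \eqref{eq:tail}, its $L^m$ norm is at most $C_m\exp(-c_m\ell(z)/\sqrt t)$. The squares of these bounds add up to at most $C_mt^{(d+1)/2}$.

(3) Here $\E\Phi=0$. A tracer contributes $\pm m_n(F(\tilde z+\Delta)-F(\tilde z))$ to $\Phi-\Phi^z$, where $\tilde z$ is the rescaled starting point and $\Delta$ the rescaled displacement. For a fixed $\Delta$, the squares of these terms add up over $z$ to at most $C_F|\Delta|^2$. Lemma~\ref{lem:tracer} gives $\E(|\Delta|^2\mid\eta_0)\le Cs$, and we conclude as in (1).
\end{proof}

\subsection{Evolution of the density}

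On the line, two gliders that move towards each other cannot both survive. The next proposition is a quantitative form of this fact that holds in every dimension.

\begin{definition}[Clashing sets]
Two finite sets $Q,Q'\subset\Z^d$ \emph{clash at scale $(L,M)$} if for all $x\in Q$ and $x'\in Q'$ there is $u\in[L^2,ML^2]$ such that $|x'-x-uw|\le ML$.
\end{definition}

\begin{proposition}[Clashes decrease the density]\label{prop:clash}
For every $M\ge1$ there is $C_M$ such that, if $L$ is large enough and $Q,Q'$ clash at scale $(L,M)$, then for all $t\ge0$
\[\E\min\big(\eta_t^+(Q),\eta_t^-(Q')\big)\le C_M\Big(L^{d-1}+(|Q|+|Q'|)\big(\rho(t)-\rho(t+(M+1)L^2)\big)\Big).\]
\end{proposition}

\begin{lemma}\label{lem:moments}
Consider independent $A$-walks started in $Q$ and $B$-walks started in $Q'$. For two walks $o,o'$ of opposite types, let $\ell_{oo'}$ be the time they spend at the same site during $[L^2,(M+1)L^2]$. If $o''\ne o'$ has the type of $o'$, then, with constants depending on $M$,
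\[\E\,\ell_{oo'}\ge cL^{1-d},\qquad \E\,\ell_{oo'}^2\le CL^{1-d},\qquad\E\,\ell_{oo'}\ell_{oo''}\le CL^{2-2d}.\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
The first bound is (W2) integrated over the times $[u,u+L]$. Suppose that $o$ is an $A$-walk $X$ and that $o'$ starts from $x'$; the other case is symmetric. By (W1),
\[\E(\ell_{oo'}\mid X)\le CL^{-d}\int_0^\infty\big(1+|(X_s-x'-sv_B)\cdot\e|/L\big)^{-2}ds.\]
By (W3), this has mean at most $CL^{1-d}$ and second moment at most $CL^{2-2d}$. The third bound follows because $\ell_{oo'}$ and $\ell_{oo''}$ are independent given $X$. Finally, the relative walk is transient, so the Markov property gives $\E\,\ell_{oo'}^2\le C\,\E\,\ell_{oo'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:clash}]
Condition on the history up to time $t$ and let $m$ be the minimum in the statement. Choose $m$ living $A$-particles in $Q$ and $m$ living $B$-particles in $Q'$. Their future putative paths are independent walks. Put $\ell_o=\sum_{o'}\ell_{oo'}$, and let $\mathcal C$ be the set of chosen particles that are dead at time $t+(M+1)L^2$. If $\ell_{oo'}>0$, then $o$ or $o'$ belongs to $\mathcal C$. Summing over unordered pairs,
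\[\sum_{\{o,o'\}}\ell_{oo'}\le\sum_{o\in\mathcal C}\ell_o\le|\mathcal C|^{1/2}\Big(\sum_o\ell_o^2\Big)^{1/2}.\]
For $m\ge1$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:moments} now give
\[\E|\mathcal C|\ge\frac{c\,m^4L^{2-2d}}{m^2L^{1-d}+m^3L^{2-2d}}=\frac{c\,m^2}{L^{d-1}+m}\ge\frac c2\,(m-L^{d-1}).\]
Without the conditioning, $\E|\mathcal C|\le(|Q|+|Q'|)(\rho(t)-\rho(t+(M+1)L^2))$.
\end{proof}

\subsection{The order of the density}

\begin{theorem}[Order of decay]\label{thm:order}
In every dimension, for $t\ge1$,
\[c\,t^{-(d+1)/4}\le\rho(t)\le C\,t^{-\min\{(d+1)/4,\,1\}}.\]
\end{theorem}

\begin{proof}
\textbf{Upper bound.} Put $\nu=\min\{(d+1)/4,1\}$. Let $Q$ be the set of sites such that $0\le x\cdot\e<|w|L^2$ and $|x^\perp|\le L$. Let $Q'$ be its translate by a lattice vector closest to $3L^2w$. For large $L$ these sets clash at scale $(L,5)$, and $|Q|\asymp L^{d+1}$. By Proposition~\ref{prop:var}(1),
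\[\E\min\big(\eta_t^+(Q),\eta_t^-(Q')\big)\ge\rho(t)|Q|-2\s|Q|^{1/2}.\]
Proposition~\ref{prop:clash} then yields, for some $c\in(0,1)$,
\[\rho(t+6L^2)\le(1-c)\rho(t)+C\big(L^{-(d+1)/2}+L^{-2}\big)\le(1-c)\rho(t)+CL^{-2\nu}.\]
Fix $j$ such that $(1-c)^j\le1/4$, and iterate this inequality $j$ times with $6jL^2=t$. We obtain $\rho(2t)\le\rho(t)/4+Ct^{-\nu}$ for large $t$. Since $1/4<2^{-\nu}$, the upper bound follows.

\textbf{Lower bound.} Fix a nonzero Lipschitz function $F\ge0$ with compact support. By the central limit theorem, $\E|\langle F,\xi^n\rangle|\ge c$ for large $n$. By Proposition~\ref{prop:var}(3) we can fix $s>0$ such that $\E|\langle F,a_s^n-b_s^n\rangle|\ge c/2$ for large $n$. This expectation is at most $C\D_n(s)$, so $\rho(n^2s)\ge cn^{-(d+1)/2}$.
\end{proof}

\subsubsection*{Example: opposite biases} Let both species perform simple random walks of rate $1$, except that the jumps $\pm e_1$ have rates $(1\pm u)/2d$ for $A$ and $(1\mp u)/2d$ for $B$, where $0<u\le1$. Then $|w|=2u/d$. However small the bias, the exponents in dimensions $1,2,3$ are $\frac12,\frac34,1$. For $u=0$ they are $\frac14,\frac12,\frac34$ \cite{BL91}.

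\section{Clashing particles: exact asymptotics}\label{sec:exact}

For the gliders automaton, the presence of a particle is equivalent to the partial sums of the initial configuration having a strict minimum at one end of a window \cite{BF,HS}. The same description says that the number of particles that have crossed a given line is a maximum of partial sums. We show that a formula of this kind holds at large scale for $d\le2$, once transversal diffusion is taken into account.

The proof has three steps. We take a subsequential limit and cut it into \emph{sheets}, made of the particles that share the same label $p$ or $q$. We deduce from Proposition~\ref{prop:clash} that two sheets have disjoint supports when they cross. We then show that this property determines the mass that crosses a line. High dimensions are treated separately in Section~\ref{sec:high}.

Until Section~\ref{sec:high} we assume $d\le2$. We write the proofs for $d=2$, where $y\in\R$. They apply to $d=1$ by deleting the variable $y$. The heat operators below are then the identity, and the sets, integrals and weights in $y$ are omitted.

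\subsection{A recursion driven by white noise}\label{sec:recursion}

Let $\alpha=\sum_z\omega_A(z)|z^\perp|^2$ and $\beta=\sum_z\omega_B(z)|z^\perp|^2$. Let $g_u$ be the centred Gaussian density of variance $u$. We denote by $P^A_t$ and $P^B_t$ the convolutions in $y$ with $g_{\alpha t}$ and $g_{\beta t}$. For a standard white noise $\xi$ on $\R^d$ and $p+q\ge0$, put
\[\Xi(p,q)(y)=\int_{-p}^{q}\!\int g_{\beta(p+q')+\alpha(q-q')}(y-y')\,\xi(dq',dy').\]

\begin{definition}[Discrete potential]\label{def:scheme}
For $\eps>0$, consider the grid $p_i=i\eps$, $q_j=j\eps$ and the intervals $I_i=(p_{i-1},p_i]$, $J_j=(q_{j-1},q_j]$. Put $S=P^B_\eps$, $S'=P^A_\eps$ and $\zeta_{ij}=\Xi(p_i,q_j)-S'\,\Xi(p_i,q_{j-1})$. We define functions of $y$ by $\widehat U^\eps_{ij}=0$ if $i+j=0$, and
\[\widehat U^\eps_{ij}=\max\big(S\widehat U^\eps_{i-1,j},\ S'\widehat U^\eps_{i,j-1}+\zeta_{ij}\big)\qquad\text{if }i+j\ge1.\]
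\end{definition}

In words, $\widehat U^\eps$ is the value of a game played backwards in time. At each step a walker chooses to move as a $B$-particle, or to move as an $A$-particle and collect the reward $\zeta$. When $d=1$ we have $\zeta_{ij}=\xi(J_j)$, so $\widehat U^\eps_{ij}$ is the maximum of a Gaussian random walk with $i+j$ steps. In both dimensions, stationarity in $y$ and the scaling of white noise give
\begin{equation}\label{eq:scaling}
\E\,\widehat U^\eps_{N,0}(y)=\eps^{(3-d)/4}\,\E\,\widehat U^1_{N,0}(0).
\end{equation}

\begin{theorem}[Amplitude in low dimension]\label{thm:low}
Let $d\le2$. The limit
\[\kappa=\frac{3-d}4\lim_{N\to\infty}N^{-(3-d)/4}\,\E\,\widehat U^1_{N,0}(0)\]
exists in $(0,\infty)$, and $\rho(t)\sim\kappa\,\s\,|w|^{-1/2}\,t^{-(d+1)/4}$ as $t\to\infty$.
\end{theorem}

The maximum of a Brownian motion on $[0,1]$ has mean $\sqrt{2/\pi}$, so the constant is explicit on the line.

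\begin{corollary}[Dimension one]
If $d=1$, then $\rho(t)\sim\s/\sqrt{2\pi|w|t}$.
\end{corollary}

\subsection{The limiting system}\label{sec:limit}

Fix a sequence of scales $n\to\infty$. By Theorem~\ref{thm:order}, $\D_n(t)\le Ct^{-(d+1)/4}$. After extraction, the monotone functions $\D_n$ converge to a function $\D$ at its continuity points. Choose $\tau>0$ such that $\D$ is continuous at every point of $\T=\tau\mathbb Q_{>0}$.

Let $k^n$ be the measure on $\{p+q>0\}$ that puts the mass $m_n$ at the point $(p,q,y)$ of each annihilation. All our measures have locally bounded expectations. After a further extraction, the family made of $k^n$, of $(a^n_t,b^n_t)_{t\in\T}$ and of $\xi^n$ converges in law to a family $k$, $(a_t,b_t)_{t\in\T}$, $\xi$. Here the measures carry the vague topology, and $\xi^n$ is tested against a countable dense set of smooth functions. The rescaled lattice becomes dense, so the limit is invariant in law under the translations $(p,q,y)\mapsto(p+z,q-z,y+z')$.

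\begin{proposition}[Properties of the limit]\label{prop:limit}
Let $s,t,\eps\in\T$. The following statements hold, as do the symmetric ones for $b$.
\begin{enumerate}
\item The measure $\E\,a_t$ is $\D(t)$ times Lebesgue measure. If $Q$ is a box of length $t$ and width $\sqrt t$, then $\|a_t(Q)\|_{L^m}\le C_mt^{(d+1)/4}$.
\item If $s<t$, then
\[a_t(dp,\cdot)=P^A_{t-s}a_s(dp,\cdot)-\int_{s<p+q\le t}P^A_{t-p-q}\,k(dp,dq,\cdot).\]
\item If $F_s\in L^1\cap L^2$ and $F_s\to F$ in $L^2(dq\,dy)$ as $s\downarrow0$, then $\langle F_s,a_s-b_s\rangle\to\langle F,\xi\rangle$ in mean square.
\item Let $M\ge4$ be an integer. Let $I,J$ be intervals of length $\eps$ such that $p+q-s\in[\eps,4\eps]$ on $I\times J$, and let $Y$ be an interval of length at most $M\sqrt\eps$. Then
\[\E\min\big(a_s(I\times Y),b_s(J\times Y)\big)\le C_M\,\eps^{(d+1)/2}\big(\D(s)-\D(s+(M+1)\eps)\big).\]
\end{enumerate}
\end{proposition}

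\begin{proof}
(1) This follows from Theorem~\ref{thm:order} and Proposition~\ref{prop:var}(1)--(2), which also gives uniform integrability.

(2) Let $F(p,y)$ be smooth with compact support. Apply Dynkin's formula to $u\mapsto\langle P^A_{t-u}F,a^n_u\rangle$ on $[s,t]$, viewing an annihilation as a jump followed by a removal. In the coordinates $(p,y)$ an $A$-walk is centred, and its jumps have order $n^{-2}$ in $p$ and $n^{-1}$ in $y$. Its rescaled generator is therefore $\frac\alpha2\partial_y^2+O(1/n)$ on these test functions. The motion contributes a term of mean absolute value $O(1/n)$ and a martingale of variance $O(m_n)$. The removals contribute the integral against $k^n$. We can pass to the limit for two reasons. The first moments control the tails in $y$, and $k$ charges neither of the planes $p+q=s$ and $p+q=t$, because $\D$ is continuous at $s$ and $t$.

(3) Proposition~\ref{prop:var}(1) gives $\E\langle F,a_s-b_s\rangle^2\le\|F\|_2^2$ for continuous $F$ with compact support. This extends to $L^1\cap L^2$ by (1). By density we may therefore assume that $F_s=F$ is smooth with compact support, and Proposition~\ref{prop:var}(3) applies.

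(4) The corresponding sets of sites clash at scale $(n\sqrt\eps,M)$. Multiply the inequality of Proposition~\ref{prop:clash} by $m_n$. The first term on the right vanishes in the limit, since $m_nn^{d-1}\to0$ for $d\le2$.
\end{proof}

\begin{definition}[Sheets]
Fix $\delta\in\T$ and let $\lambda_A(dp)=\int e^{-|y|}a_\delta(dp,dy)$. By Proposition~\ref{prop:limit}(2) and positivity, the restriction of $k$ to $\{p+q>\delta\}$ vanishes over every $\lambda_A$-null set of labels $p$. So we can disintegrate this restriction as $\lambda_A(dp)k^p(dt,dy)$, where $t=p+q$, and write $a_\delta=\lambda_A(dp)a_\delta^p(dy)$. The \emph{sheet} with label $p$ is
\[A^p(t)=P^A_{t-\delta}a^p_\delta-\int_{(\delta,t]}P^A_{t-u}k^p(du,\cdot),\qquad t>\delta.\]
We define $\lambda_B$ and the sheets $B^q(t)$ symmetrically.
\end{definition}

For almost every $p$ we have $A^p(t)\le P^A_{t-s}A^p(s)$ whenever $\delta<s<t$. Furthermore $a_t=\lambda_A(dp)A^p(t)$ for $t\in\T$, $t>\delta$. Hence $A^p(t)\ge0$ for $t\in\T$, and letting such times decrease shows that $A^p(t)\ge0$ for all $t>\delta$. Being dominated by $P^A_{t-\delta}a^p_\delta$, each $A^p(t)$ has a density $A^p(t,y)$. Since $\int e^{-|y|}a_\delta^p(dy)=1$, for every $T$ we have
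\begin{equation}\label{eq:sheet}
\big(\partial_t-\tfrac\alpha2\partial_y^2\big)A^p\le0,\qquad 0\le A^p(t,y)\le C_{\delta,T}\,e^{|y|}\quad(2\delta\le t\le T+1).
\end{equation}

By Proposition~\ref{prop:limit}(2), the measure $\mathsf a_q(dp,dy)=A^p(p+q,y)\lambda_A(dp)dy$ does not depend on the choice of $\delta<p+q$. It is thus defined on all of $\{p>-q\}$. It records the $A$-particles that cross the line with label $q$. We define $\mathsf b_p(dq,dy)$ in the same way.

\begin{definition}[Potentials]
For $p+q\ge0$ we define two nonnegative functions of $y$ by
\[U(p,q)=\int_{(-q,p]}P^B_{p-p'}\,\mathsf a_q(dp',\cdot),\qquad V(p,q)=\int_{(-p,q]}P^A_{q-q'}\,\mathsf b_p(dq',\cdot).\]
\end{definition}

\begin{lemma}\label{lem:potential}
\begin{enumerate}
\item For each $(p,q)$ we have $\E\,U(p,q)=\int_0^{p+q}\D(t)dt$ and, almost surely, $U(p,q)-V(p,q)=\Xi(p,q)$.
\item For every bounded range of labels there is an almost surely finite $K$, which does not depend on $\delta$, such that in this range
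\[U(p,q)(y)\le K(p+q)^{1/8}(1+|y|)\qquad\text{whenever }p+q\le1.\]
Moreover, $\lambda_A$ and $\lambda_B$ almost surely have no atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take expectations in Proposition~\ref{prop:limit}(2) and use translation invariance. We find that $\E\,k$ is the product of Lebesgue measure in space and of $-d\D$ in time. Hence $\E\,\mathsf a_q=\D(p+q)\,dp\,dy$, which gives the first formula.

For $s\in\T$ with $s<p+q$, let $U^s$ and $V^s$ be the parts of $U$ and $V$ that come from times larger than $s$. Put $G=P^B_{p-p'}P^A_{q-q'}$. Consider the triangle $\{p'\le p,\ q'\le q,\ p'+q'>s\}$, whose base lies on the line $p'+q'=s$. By the definition of the sheets, $U^s$ is the integral of $G$ against $a_s$ on the base, minus the integral of $G$ against $k$ on the triangle. The same holds for $V^s$, with $b_s$ in place of $a_s$; the endpoints of the base almost surely carry no mass. The terms in $k$ cancel in $U^s-V^s$. We let $s\downarrow0$ and apply Proposition~\ref{prop:limit}(3).

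(2) For each $s=\tau2^{-l}\le1$, tile the range with boxes $Q$ of length $s$ and width $\sqrt s$, and let $y_Q$ be the transversal coordinate of the centre of $Q$. By Proposition~\ref{prop:limit}(1),
\[\E\sum_{s}\sum_Q\Big(\frac{a_s(Q)}{s^{(d+1)/4-1/8}(1+|y_Q|)}\Big)^{16}\le C\sum_ss^{2-3/2}<\infty.\]
So there is a finite random $K'$ with the following property. For all such $s$, all intervals $I$ of length at most $2s$ in the range, and all variances $u$ between $\alpha s$ and a fixed constant,
\begin{equation}\label{eq:K}
\big(g_u*a_s(I,\cdot)\big)(y)\le K's^{1/8}(1+|y|).
\end{equation}
In the part of $U$ where $p'+q\in(2s,4s]$, we bound $\mathsf a_q$ by $P^A_{p'+q-s}a_s$. The resulting Gaussian kernels have variances that are at least $\alpha s$ and differ by at most $Cs$. They are therefore bounded by a constant times a single kernel $g_u$. Summing \eqref{eq:K} over $s$ gives the bound on $U$.

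Finally, for $|I|=s<\delta/2$ we have $a_\delta(I,\cdot)\le P^A_{\delta-s}a_s(I,\cdot)$. Hence \eqref{eq:K} gives $\lambda_A(I)\le CK's^{1/8}$, and $\lambda_B$ is treated symmetrically.
\end{proof}

\subsection{Segregation of the sheets}

\begin{proposition}[Crossing sheets are disjoint]\label{prop:segregation}
Almost surely, for $\lambda_A\otimes\lambda_B$-almost every $(p,q)$ such that $p+q\ge3\delta$,
\[A^p(p+q,y)\,B^q(p+q,y)=0\quad\text{for almost every }y.\]
\end{proposition}

\begin{proof}
We work in a bounded region of $(p,q,y)$. Fix an integer $R$ and take a small $\eps\in\T$. Cut the $y$-axis into intervals $Y_l$ of length $\sqrt\eps$, and let $Y_l^R$ be the $R\sqrt\eps$-neighbourhood of $Y_l$.

For $(p,q)\in I_i\times J_j$ put $s=(i+j-4)\eps$, so that $p+q-s\in(2\eps,4\eps]$. We have $A^p(p+q)\le P^A_{p+q-s}A^p(s)$. By \eqref{eq:sheet}, for $y\in Y_l$,
\[A^p(p+q,y)\le h_R+C\eps^{-1/2}\int_{Y_l^R}A^p(s,y')dy',\]
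where $h_R$ does not depend on $\eps$ and tends to $0$ as $R\to\infty$. The same bound holds for $B^q$. Therefore
\begin{align*}
\iiint(A^p-h_R)^+(B^q-h_R)^+\,dy\,d\lambda_A\,d\lambda_B
&\le C\eps^{-1/2}\sum_{i,j,l}a_s(I_i\times Y_l^R)\,b_s(J_j\times Y_l^R)\\
&\le C_R\max_{i,j}\big(\lambda_A(I_i)+\lambda_B(J_j)\big)\,\Sigma_\eps,
\end{align*}
where $\Sigma_\eps=\sum_{i,j,l}\min\big(a_s(I_i\times Y_l^R),b_s(J_j\times Y_l^R)\big)$. The second line uses \eqref{eq:sheet} again.

For each value of $s$ there are $O(\eps^{-(d+1)/2})$ terms in $\Sigma_\eps$. The bounds of Proposition~\ref{prop:limit}(4) then telescope in $s$, and give $\E\,\Sigma_\eps\le C_R\D(\delta)$. The maximum tends to $0$ because $\lambda_A$ and $\lambda_B$ have no atoms. So the right-hand side tends to $0$ in probability, while the left-hand side does not depend on $\eps$. The left-hand side must vanish, and we let $R\to\infty$.
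\end{proof}

When $d=1$, a sheet that has vanished stays equal to zero. When $d=2$, diffusion refills the places where it was emptied. The next lemma shows that this seldom happens quickly.

\begin{lemma}[Rough points]\label{lem:rough}
Let $d=2$ and fix $h,R,y_0,T>0$. For every small $\eps$ and almost every sheet $u=A^p$, there is a set of \emph{rough} points in $[3\delta,T]\times[-y_0,y_0]$ with the following properties.
\begin{enumerate}
\item Its Lebesgue measure is at most $C\eps$, uniformly in $p$. For fixed $p$, this measure is $o(\eps)$ as $\eps\to0$.
\item Suppose that $(t,y)$ is not rough, and put $Y=[y-R\sqrt\eps,y+R\sqrt\eps]$. If $u(s,\cdot)$ vanishes on half of $Y$ for some $s\in[t-\eps,t]$, then $u(t,\cdot)\le h$ on $Y$.
\end{enumerate}
The same holds for the sheets $B^q$.
\end{lemma}

\begin{proof}
The function $u$ is a nonnegative bounded subsolution on a neighbourhood of the rectangle. Multiply the inequality in \eqref{eq:sheet}, after mollification, by the mollified $u$ times the square of a cutoff. This gives the usual energy estimate $\iint u_y^2\le C$ on a smaller neighbourhood, uniformly in $p$.

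Let $Y'$ be the interval with the centre of $Y$ and twice its length. Let $M_\eps(t,y)$ be the average of $u_y(t,\cdot)^2$ on $Y'$ plus the average of $u_y^2$ on $[t-\eps,t]\times Y'$. We declare $(t,y)$ rough if $M_\eps(t,y)>c_0/\eps$, where $c_0$ is chosen below. We also declare rough all the points whose time lies in the null set excluded below.

(1) The measure of the rough set is at most $(\eps/c_0)\iint_{\mathrm{rough}}M_\eps\le C\eps$. The functions $M_\eps$ converge in $L^1$, so they are uniformly integrable. Their integrals over the rough sets thus tend to $0$.

(2) Put $\Theta(u)=((h/2-u)^+)^2$. We have $-h\le\Theta'\le0$ and $\Theta''\le2$ on $[0,\infty)$. Mollifying \eqref{eq:sheet} and using the convergence of $u_y$ in $L^2$, we get
\[\partial_t\Theta(u)\ge\tfrac\alpha2\partial_y^2\Theta(u)-\alpha u_y^2.\]
Let $\phi$ be the piecewise linear function equal to $1$ on $Y$ and to $0$ outside $Y'$. For $t$ outside a null set of times, $u(t,\cdot)$ belongs locally to $H^1$, and for almost every $s'<t$
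\[\int\phi\,\Theta(u(t))\ge\int\phi\,\Theta(u(s'))-\alpha\int_{s'}^t\!\!\int\Big(\frac h2|\phi'||u_y|+\phi u_y^2\Big).\]
Since $u(s')\le P^A_{s'-s}u(s)$ and $\Theta$ is nonincreasing, we can let $s'\downarrow s$. (If $s=t$ this step is not needed.) At a point that is not rough we obtain
\[\int\phi\,\Theta(u(t))\ge|Y'|\Big(\frac{h^2}{16}-\frac{\alpha h\sqrt{c_0}}{2R}-\alpha c_0\Big).\]
This is positive if $c_0$ is small, so $u(t,\cdot)<h/2$ somewhere in $Y'$. By the Cauchy--Schwarz inequality, the oscillation of $u(t,\cdot)$ on $Y'$ is at most $4R\sqrt{c_0}$. This is less than $h/2$ if $c_0$ is small.
\end{proof}

\subsection{Proof of the result in low dimension}\label{sec:proof}

Theorem~\ref{thm:low} is a consequence of the following identification of the potential.

\begin{proposition}[The potential is a function of the noise]\label{prop:identification}
Let $T\in\T$ and $\eps=T/N$. Then $U(T,0)\ge\widehat U^\eps_{N,0}\ge0$, and
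\[\E\int_0^1\big(U(T,0)-\widehat U^\eps_{N,0}\big)(y)\,dy\xrightarrow[N\to\infty]{}0.\]
\end{proposition}

\begin{proof}
We shift the grid to $p_i=i\eps+\theta$, $q_j=j\eps-\theta$, where $\theta$ is an independent uniform variable on $[0,\eps]$. Put $U_{ij}=U(p_i,q_j)$ and $H_{ij}=U_{ij}-\widehat U^\eps_{ij}$. By translation invariance, the shift does not change the law of $(U_{N,0},H_{N,0})$. Only the indices with $i\le N$, $j\le0$ and $i+j\ge0$ are involved, and all the sums below are restricted to them.

\medskip\noindent\textbf{Step 1: outgoing masses.} By Lemma~\ref{lem:potential}(1), for $i+j\ge1$,
\begin{align*}
\bar a_{ij}&:=\int_{I_i}P^B_{p_i-p}\,\mathsf a_{q_j}(dp,\cdot)=U_{ij}-SU_{i-1,j},\\
\bar b_{ij}&:=\int_{J_j}P^A_{q_j-q}\,\mathsf b_{p_i}(dq,\cdot)=U_{ij}-S'U_{i,j-1}-\zeta_{ij}.
\end{align*}
Both are nonnegative, so $0\le H_{ij}\le U_{ij}$ by induction. The definition of $\widehat U^\eps$ also gives
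\begin{equation}\label{eq:H}
H_{ij}\le\min\big(SH_{i-1,j}+\bar a_{ij},\ S'H_{i,j-1}+\bar b_{ij}\big).
\end{equation}
The law of $U_{N,0}$ does not depend on $N$, and its integral over $[0,1]$ has finite mean. It is therefore enough to show that $\int_0^1H_{N,0}\,dy\to0$ in probability.

\medskip\noindent\textbf{Step 2: one of the outgoing masses is small.} Fix a small $\delta\in\T$, then $h>0$, and put $N_0=\lceil4\delta/\eps\rceil$. We claim that there are functions $\err_{ij}\ge0$ such that, for $i+j>N_0$ and almost every $y$,
\begin{equation}\label{eq:dichotomy}
\bar a_{ij}\le2h\lambda_A(I_i)\cosh2y+\err_{ij}\qquad\text{or}\qquad\bar b_{ij}\le2h\lambda_B(J_j)\cosh2y+\err_{ij},
\end{equation}
and such that $\sum_{i,j}\|\err_{ij}\|_{L^1(dy)}\to0$ in probability as $\eps\to0$.

When $d=1$ the sheets are nonincreasing in time. Proposition~\ref{prop:segregation} then gives $\bar a_{ij}\bar b_{ij}=0$, and we take $\err_{ij}=0$.

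Let $d=2$. By \eqref{eq:sheet} there is $y_0$ such that \eqref{eq:dichotomy} holds for $|y|>y_0$ with $\err_{ij}(y)=0$. By \eqref{eq:sheet} again, we can choose $R$ such that the following holds for $|y|\le y_0$: when a sheet is smoothed by $P^A_u$ or $P^B_u$ with $u\le\eps$, the points outside $Y=[y-R\sqrt\eps,y+R\sqrt\eps]$ contribute at most $h$ to its value at $y$. We apply Lemma~\ref{lem:rough} with these parameters.

Fix $(i,j)$ and $|y|\le y_0$. Say that $p\in I_i$ is rough if $(p+q_j,y)$ is rough for $A^p$. Say that $p$ is \emph{high} if it is not rough and $A^p(p+q_j,\cdot)$ exceeds $h$ somewhere in $Y$. Use the same words for $q\in J_j$, with the time $p_i+q$.

The high labels cannot have positive measure for both $\lambda_A$ and $\lambda_B$. Otherwise some pair $(p,q)$ of high labels would satisfy the conclusion of Proposition~\ref{prop:segregation}. One of the two sheets would then vanish on half of $Y$ at time $p+q$, which contradicts Lemma~\ref{lem:rough}(2). Hence \eqref{eq:dichotomy} holds with
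\[\err_{ij}(y)=C\lambda_A(\{p\in I_i\text{ rough}\})+C\lambda_B(\{q\in J_j\text{ rough}\}).\]
For a fixed sheet $A^p$, sum over $j$ the measure of the set of $y$ at which $p$ is rough, and average over $\theta$. The result is at most $\eps^{-1}$ times the measure of the rough set of $A^p$. By Lemma~\ref{lem:rough}(1), this is bounded and tends to $0$. Dominated convergence with respect to $\lambda_A$, and likewise with respect to $\lambda_B$, proves the claim.

\medskip\noindent\textbf{Step 3: two ways of propagating errors.} Let $\chi_{ij}(y)\in\{0,1\}$ indicate that the first alternative of \eqref{eq:dichotomy} holds. Consider the linear and order-preserving operation
\[(\mathcal LH)_{ij}=\chi_{ij}\,SH_{i-1,j}+(1-\chi_{ij})\,S'H_{i,j-1}.\]
By \eqref{eq:H} and \eqref{eq:dichotomy} we have $H\le H^1+H^2$, where $H^1=U$ and $H^2=0$ on the level $i+j=N_0$ and, above this level,
\[H^1_{ij}=(\mathcal LH^1)_{ij}+2h\big(\chi_{ij}\lambda_A(I_i)+(1-\chi_{ij})\lambda_B(J_j)\big)\cosh2y,\qquad H^2_{ij}=(\mathcal LH^2)_{ij}+\err_{ij}.\]

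We bound $H^1$ pointwise. The operators $S$ and $S'$ multiply $\cosh2y$ by at most $e^{C\eps}$, with $C=2\max(\alpha,\beta)$. By Lemma~\ref{lem:potential}(2) and induction,
\begin{equation}\label{eq:H1}
H^1_{ij}(y)\le e^{C(i+j)\eps}\Big(2K(5\delta)^{1/8}+2h\sum_{i'\le i}\lambda_A(I_{i'})+2h\sum_{j'\le j}\lambda_B(J_{j'})\Big)\cosh2y.
\end{equation}

We bound $H^2$ in $L^1$, using the contraction property familiar from monotone schemes for conservation laws. Put $\Delta^A_{ij}=H^2_{ij}-SH^2_{i-1,j}$ and $\Delta^B_{ij}=H^2_{ij}-S'H^2_{i,j-1}$, both being $0$ on the level $N_0$. Since $S$ and $S'$ commute,
\[W_{ij}:=S'H^2_{i,j-1}-SH^2_{i-1,j}=S'\Delta^A_{i,j-1}-S\Delta^B_{i-1,j}.\]
Furthermore $\Delta^A_{ij}=(1-\chi_{ij})W_{ij}+\err_{ij}$ and $\Delta^B_{ij}=-\chi_{ij}W_{ij}+\err_{ij}$. Therefore
\[\|\Delta^A_{ij}\|_1+\|\Delta^B_{ij}\|_1\le\|\Delta^A_{i,j-1}\|_1+\|\Delta^B_{i-1,j}\|_1+2\|\err_{ij}\|_1.\]
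These inequalities telescope when summed over $(i,j)$. As $H^2_{N,0}=\sum_iS^{N-i}\Delta^A_{i,0}$, we get
\[\|H^2_{N,0}\|_1\le\sum_i\|\Delta^A_{i,0}\|_1\le2\sum_{i,j}\|\err_{ij}\|_1.\]
This tends to $0$ in probability by Step 2. In \eqref{eq:H1} the two sums are bounded independently of $\eps$ and $h$, and $K$ does not depend on $\delta$. We conclude by letting $\eps\to0$, then $h\to0$, then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Combining Proposition~\ref{prop:identification}, Lemma~\ref{lem:potential}(1) and \eqref{eq:scaling}, we obtain for $T\in\T$
\[\int_0^T\D(t)dt=T^{(3-d)/4}\lim_{N\to\infty}N^{-(3-d)/4}\,\E\,\widehat U^1_{N,0}(0).\]
So the limit that defines $\kappa$ exists. Since $\D$ is monotone, $\D(t)=\kappa t^{-(d+1)/4}$ for all $t>0$. This function does not depend on the subsequence, so $\D_n(1)\to\kappa$ as $n\to\infty$, which is the announced equivalent. Theorem~\ref{thm:order} shows that $\kappa>0$.
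\end{proof}

\subsection{High dimensions}\label{sec:high}

Define $\gamma$ by $\gamma^{-1}=\int_0^\infty\pi_t(0)dt$. It is the jump rate of the relative walk multiplied by its probability of never returning to the origin. If $\mathcal R_s$ is the set of sites visited by this walk up to time $s$, then $\E|\mathcal R_s|\sim\gamma s$ \cite[\S4]{Spitzer}.

\begin{theorem}[Amplitude in high dimension]\label{thm:high}
If $d\ge4$, then $\rho(t)\sim1/(\gamma t)$.
\end{theorem}

\begin{corollary}[Kang--Redner asymptotics]
The estimate \eqref{eq:KR} holds in every dimension.
\end{corollary}

We first derive an approximate rate equation, and then exclude its trivial solution.

\begin{lemma}[Rate equation]\label{lem:rate}
Let $d\ge4$ and $u=t^{0.9}+t^{0.95}$. As $t\to\infty$,
\[\rho(t)-\rho(t+u)=\gamma u\rho(t)^2+o(ut^{-2}).\]
\end{lemma}

\begin{proof}
Let $r,s\ge1$ and write $\rho=\rho(t)$. We build a graph on the particles alive at time $t$. An $A$-particle and a $B$-particle are joined if their putative paths meet during $I=[t+r,t+r+s]$. Let $\mathcal E$ be the expected number of edges per site. Let $\mathcal E'$ be the expected number per site of edges that share an end with another edge.

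Each annihilation during $I$ is an edge. Conversely, if the two ends of an isolated edge are alive at time $t+r$, they annihilate each other during $I$. Hence
\begin{equation}\label{eq:sandwich}
\mathcal E-\mathcal E'-2\big(\rho(t)-\rho(t+r)\big)\le\rho(t+r)-\rho(t+r+s)\le\mathcal E.
\end{equation}

We count the edges according to the putative position of their $A$-end at time $t+r$. Given $\eta_t$, the expected number of $A$-particles whose putative position is then the origin is $\Gamma=\sum_x\eta_t^+(x)\pi_r^A(-x)$. The subsequent path $X$ of such a particle is independent of $\eta_t$. Given $X$ and $\eta_t$, its degree is a sum of independent Bernoulli variables. The mean of this sum is
\[\Lambda=\langle f_X,\eta_t^-\rangle,\qquad f_X(x)=\E\Big(\sum_{z\in\mathcal R_s}\pi^B_r(z-x)\ \Big|\ X\Big),\]
where $\mathcal R_s$ is the range of $X$ minus an independent $B$-walk. Thus $\mathcal E=\E\,\Gamma\Lambda$. The edges whose $A$-end has degree at least $2$ have density at most $\E\,\Gamma\min(\Lambda,\Lambda^2)$.

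We have $\E\|f_X\|_1=\E|\mathcal R_s|$ and $\E\|f_X\|_1^2\le Cs^2$. Let $\psi$ be the law at time $r$ of the difference of two independent $B$-walks. By Jensen's inequality and the Markov property at each jump of the relative walk, and then by (W1) and (W3),
\[\E\|f_X\|_2^2\le\E\sum_{z,z'\in\mathcal R_s}\psi(z-z')\le Cs\int_0^\infty\E\,\psi(Z_{s'})\,ds'\le Cs\,r^{-(d-1)/2}.\]
Put $\bar\Lambda=\rho\|f_X\|_1$. Proposition~\ref{prop:var}(1) gives
\[\|\Gamma-\rho\|_{L^2}\le Cr^{-d/4},\qquad\|\Lambda-\bar\Lambda\|_{L^2}\le Cs^{1/2}r^{-(d-1)/4}.\]
Now $\bar\Lambda$ is independent of $\Gamma$, and $\min(\Lambda,\Lambda^2)\le\bar\Lambda^2+2|\Lambda-\bar\Lambda|$. Treating the $B$-ends symmetrically, we obtain
\[\big|\mathcal E-\rho^2\,\E|\mathcal R_s|\big|\le Cs^{1/2}r^{-(2d-1)/4},\qquad\mathcal E'\le C\rho^3s^2+C(\rho+r^{-d/4})s^{1/2}r^{-(d-1)/4}.\]

Take $r=t^{0.9}$ and recall that $\rho(t)\le C/t$. For $s\in[r,t^{0.95}]$, both right-hand sides are $o(st^{-2})$, because $d\ge4$ and $0.9\cdot\frac94>2$. The upper bound in \eqref{eq:sandwich}, applied at time $t-r$ with $s=r$, gives $\rho(t)-\rho(t+r)\le Crt^{-2}$. It remains to apply \eqref{eq:sandwich} at time $t$ with $s=t^{0.95}$.
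\end{proof}

\begin{lemma}\label{lem:nontrivial}
If $d\ge4$, then $\limsup_{t\to\infty}t\rho(t)>0$.
\end{lemma}

\begin{proof}
Put $\varphi=t^{-1}\int_t^{2t}\pi_u\,du$. By (W1) and $w\ne0$, we have $\|\varphi\|_2^2\le\|\varphi\|_\infty\le Ct^{-(d+1)/2}$.

When two putative paths meet, they stay together for a unit time with probability bounded below. So the expected number of annihilations per site during $[\frac72t,\frac92t]$ is at most
\[C\sum_x\E\big[\eta_t^+(-x)\eta_t^-(0)\big]\int_{5t/2}^{7t/2+1}\pi_u(x)\,du.\]
For $t\ge4$ the integral is at most $4t\,(\varphi*\varphi)(x)$. By translation invariance and Proposition~\ref{prop:var}(1),
\[\rho(\tfrac72t)-\rho(\tfrac92t)\le Ct\,\E\big[\langle\varphi(-\,\cdot),\eta_t^+\rangle\langle\varphi,\eta_t^-\rangle\big]\le Ct\big(\rho(t)^2+t^{-(d+1)/2}\big).\]
Put $\Psi(T)=\sup_{t\ge T}t\rho(t)$. Summing along geometric sequences of ratio $9/7$ gives
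\[\Psi(\tfrac72T)\le C\big(\Psi(T)^2+T^{(3-d)/2}\big).\]
If $\Psi$ tended to $0$, iterating this would give $\Psi(T)=O(T^{(3-d)/2})$. But $\Psi(T)\ge cT^{(3-d)/4}$ by Theorem~\ref{thm:order}, and the two bounds are incompatible when $d>3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Define $t_1=1$ and $t_{j+1}=t_j+t_j^{0.9}+t_j^{0.95}$. Put $x_j=t_j\rho(t_j)$ and $h_j=(t_{j+1}-t_j)/t_j$. The sequence $(x_j)$ is bounded, and Lemma~\ref{lem:rate} reads
\[x_{j+1}-x_j=h_j\big(x_j-\gamma x_j^2+o(1)\big),\qquad h_j\to0,\quad\sum_jh_j=\infty.\]
Fix a small $\eps>0$. For large $j$, the sequence increases by at least $c_\eps h_j$ when $x_j\in[\eps,\gamma^{-1}-\eps]$. It decreases by at least $c_\eps h_j$ when $x_j\ge\gamma^{-1}+\eps$. By Lemma~\ref{lem:nontrivial} and the monotonicity of $\rho$, it exceeds $\eps$ infinitely often. Its steps tend to $0$, so $x_j\to\gamma^{-1}$. We conclude because $\rho$ is monotone and $t_{j+1}/t_j\to1$.
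\end{proof}

Two questions are left open. In dimension three the term $m_nn^{d-1}$ in the proof of Proposition~\ref{prop:limit}(4) does not vanish, so our segregation argument fails, and we do not know whether $t\rho(t)$ converges. In dimension two, Definition~\ref{def:scheme} characterises $\kappa$, but we have no closed formula to replace the mean of the Brownian maximum.

\end{document}
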